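\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\defeq}{\stackrel{\rm{def}}{=}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\title[Soliton resolution for the radial 4d cubic NLS]{Soliton resolution for the radial focusing cubic NLS in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the soliton resolution conjecture for radial solutions of the energy-critical equation $i\partial_tu+\Delta u+2|u|^2u=0$ on $\R^4$. Unless its $\dot H^1$ norm tends to infinity in finite time, every solution splits asymptotically into finitely many rescaled ground states and a radiation term. The convergence is in $\dot H^1$ and holds for all times. No assumption is made on the size, decay or smoothness of the data, and the boundedness of global solutions is part of the conclusion. The proof rests on a Lyapunov functional on the energy space, built from the first conservation law of the one-dimensional cubic NLS that lies beyond the energy.
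\end{abstract}

\maketitle

\section{Introduction}

We study radial solutions $u=u(t,x)\in\mathbb C$ of the focusing cubic NLS equation on $\R^4$,
\begin{equation}\label{E:NLS}
i\partial_tu+\Delta u+2|u|^2u=0,\qquad u(0)=u_0\in\dot H^1(\R^4).
\end{equation}
The scaling $u\mapsto\lambda^{-1}u(t/\lambda^2,x/\lambda)$ preserves both the equation and the $\dot H^1$ norm. Each $u_0$ generates a unique solution $u\in C([0,T);\dot H^1)\cap L^6_{\rm loc}([0,T);L^6)$ on a maximal interval $[0,T)$, and the energy
$$
E(u)=\int(|\nabla u|^2-|u|^4)\,dx
$$
is conserved. We use three further facts from the local theory \cite{CW,KM,KV,Tao-book}.
\begin{itemize}
\item[(F1)] If $u_{0,n}\to u_0$ in $\dot H^1$ and $t_0<T$, then the corresponding solutions exist on $[0,t_0]$ for large $n$ and converge to $u$ in $C([0,t_0];\dot H^1)$.
\item[(F2)] A solution with Schwartz data is a smooth Schwartz-valued function of $t\in[0,T)$.
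\item[(F3)] If $T<\infty$, then $u(t)$ has no strong limit in $\dot H^1$ as $t\nearrow T$.
\end{itemize}
The nonzero radial stationary solutions are the ground states $e^{i\theta}W_\lambda$, where
$$
W(x)=\frac{2}{1+|x|^2},\qquad W_\lambda(x)=\lambda^{-1}W(x/\lambda).
$$

The soliton resolution conjecture predicts that a solution whose norm does not diverge ends up as a sum of decoupled ground states and radiation. For the radial energy-critical \emph{wave} equation this is a theorem. See Duyckaerts-Kenig-Merle \cite{DKM13} in dimension three, Duyckaerts-Kenig-Martel-Merle \cite{DKMM} in dimension four, and Jendrej-Lawrie \cite{JL} in all dimensions $d\geq4$. Those proofs depend on finite speed of propagation. For equations of Schr\"odinger type, resolution has been obtained in integrable or self-dual models, for instance in \cite{BJM,KK,KKO}.

For the energy-critical NLS, the dynamics are classified below the energy of $W$ (Kenig-Merle \cite{KM}, Dodson \cite{Dod}), at that energy (Duyckaerts-Merle \cite{DM}), and to some extent slightly above it (Nakanishi-Roy \cite{NR}, in dimension three). Concentrating and multi-bubble solutions have been constructed in various dimensions \cite{OP,Jen,Kim}. For large data, the closest result known to us is that of Duyckaerts-Kenig-Merle \cite{DKM15}. It says that a bounded solution which does not scatter converges weakly, along a sequence of times and after rescaling, to a solution with precompact trajectory modulo symmetries. Tao \cite{Tao04,Tao07} proved related decompositions for subcritical powers. None of these results identifies the non-radiating part with a sum of solitons.

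Our starting point is the work of Holmer-Perelman-Roudenko \cite{HPR} and Merle-Rapha\"el-Szeftel \cite{MRS} on blow-up along a contracting sphere. There a radial cubic NLS is approximated, near a thin shell, by the \emph{one-dimensional} cubic NLS, and the blow-up profile is the soliton $\sech$. In four dimensions the link with the line is exact: in the variable $s=\log|x|$, the function $|x|W$ equals $\sech s$. We show that one of the higher conservation laws of the one-dimensional equation survives as a monotonicity formula for \eqref{E:NLS}. This leads to the following classification.

\begin{theorem}\label{T:main}
Let $u$ be a radial solution of \eqref{E:NLS} with maximal interval $[0,T)$. Exactly one of the following holds.

\emph{(a) Type I blow-up.} $T<\infty$ and $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\nearrow T$.

\emph{(b) Type II blow-up.} $T<\infty$, and there are $u^*\in\dot H^1$, an integer $J\geq1$ and functions $\theta_j(t)\in\R$, $\lambda_j(t)>0$ such that, as $t\nearrow T$,
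\begin{equation}\label{E:res-b}
\Big\|u(t)-u^*-\sum_{j=1}^Je^{i\theta_j(t)}W_{\lambda_j(t)}\Big\|_{\dot H^1}\to0,\qquad
\lambda_1\ll\dots\ll\lambda_J\ll\sqrt{T-t}.
\end{equation}

\emph{(c) Global solution.} $T=\infty$, and there are $u_+\in\dot H^1$, an integer $J\geq0$ and functions $\theta_j(t)\in\R$, $\lambda_j(t)>0$ such that, as $t\to\infty$,
\begin{equation}\label{E:res-c}
\Big\|u(t)-e^{it\Delta}u_+-\sum_{j=1}^Je^{i\theta_j(t)}W_{\lambda_j(t)}\Big\|_{\dot H^1}\to0,\qquad
\lambda_1\ll\dots\ll\lambda_J\ll\sqrt t.
\end{equation}
Here $\alpha\ll\beta$ means $\alpha/\beta\to0$. Moreover, $E(u)=E(u^*)+JE(W)$ in case \emph{(b)}, and $E(u)=\|\nabla u_+\|_{L^2}^2+JE(W)$ in case \emph{(c)}.
\end{theorem}

No bound on $u$ is assumed in Theorem \ref{T:main}. Oscillation of the norm between bounded and unbounded values, and growth in infinite time, are excluded by a second result.

\begin{theorem}\label{T:bounds}
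There is an absolute constant $C$ such that every radial solution of \eqref{E:NLS} satisfies, for $0\leq t_1\leq t\leq t_2<T$,
\begin{equation}\label{E:two-point}
\|\nabla u(t)\|_{L^2}\leq C\big(1+\|\nabla u(t_1)\|_{L^2}+\|\nabla u(t_2)\|_{L^2}\big)^{27}.
\end{equation}
If $T=\infty$, then
\begin{equation}\label{E:global-bd}
\sup_{t\geq0}\|\nabla u(t)\|_{L^2}\leq C\big(1+\|\nabla u_0\|_{L^2}\big)^{54}.
\end{equation}
\end{theorem}

\begin{remarks}
1. Collisions of bubbles are never elastic. A radial solution that is a pure multi-bubble at both ends of its lifespan is stationary; see Prop. \ref{P:inelastic}.

2. By \eqref{E:global-bd} and (F1), all radial data sufficiently close to those of a type I solution lead to finite time blow-up.

3. We do not describe the type I solutions further, and we do not determine which values of $J$ occur. The exponents in Theorem \ref{T:bounds} are not meant to be sharp.

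4. The proof uses both the cubic power and the dimension. The first provides the extra one-dimensional conservation law, and the second makes the stationary equation autonomous in $s$. We claim nothing about other dimensions, including the 3d equation of \cite{HPR}, or about nonradial solutions.
\end{remarks}

The argument runs as follows. In \S\ref{S:Lyap} we show (Lemma \ref{L:identity}) that smooth radial solutions obey
\begin{multline}\label{E:intro-id}
\frac{d}{dt}\int\Big[\Re\big(\bar u_t\,(u+x\cdot\nabla u)\big)+|u|^2\Im(\bar u\,x\cdot\nabla u)\Big]dx\\
=-2\int|u_t|^2\,dx-8\int|\Im(\bar u\nabla u)|^2\,dx.
\end{multline}
Written in the variable $s$, the functional on the left is a combination of two of the conserved quantities found by Zakharov-Shabat \cite{ZS}: the momentum and the Hamiltonian of the complex modified KdV equation. It is not defined on $\dot H^1$. We therefore add a quadratic form in the stationary defect $\Delta u+2|u|^2u$, which cancels the high frequency growth and keeps the monotonicity (Prop. \ref{P:Lyap}). The quadratic part of the resulting functional $F_K$ is a bounded monotone function of the generator of dilations. Such observables were used for linear decay estimates by Soffer \cite{Sof}.

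In \S\ref{S:bounds} we prove Theorem \ref{T:bounds}. The point is that a large excursion of the norm would dissipate more of $F_K$ than is available. In \S\ref{S:linear} we show that the \emph{time derivative} $u_t$ of a bounded solution scatters in $\dot H^{-1}$ (Prop. \ref{P:ut}). Once the radiation is subtracted, $u(t)$ is thus an approximate solution of the stationary equation at every late time. Elliptic compactness then gives Theorem \ref{T:main} in \S\ref{S:proof}.

\section{Construction of a Lyapunov functional}\label{S:Lyap}

We first fix notation. To a radial function $u$ on $\R^4$ we associate
$$
U(s)=e^su(e^s),\qquad s=\log|x|\in\R.
$$
This Emden-Fowler substitution is an isomorphism from radial $\dot H^1(\R^4)$ onto $H^1(\R)$, with
$$
\|\nabla u\|_{L^2}^2=2\pi^2\|U\|_{H^1}^2,\qquad\|u\|_{L^4}^4=2\pi^2\|U\|_{L^4}^4,
$$
where $\|U\|_{H^1}^2=\|U'\|_{L^2}^2+\|U\|_{L^2}^2$. It sends $W_\lambda$ to $\sech(s-\log\lambda)$. A prime denotes $\partial_s$, we put $D=-i\partial_s$, and we work with the real inner product $\la U,V\ra=\Re\int U\bar V\,ds$. The Fourier transform is unitary. Constants implied by $\lesssim$ are absolute.

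One has $|x|^3(\Delta u+2|u|^2u)=g(U)$, where
$$
g=g(U)\defeq U''-U+2|U|^2U.
$$
By duality, $\|\Delta u+2|u|^2u\|_{\dot H^{-1}}^2=2\pi^2\|g(U)\|_{H^{-1}}^2$. Equation \eqref{E:NLS} becomes
\begin{equation}\label{E:U}
U_t=ie^{-2s}g(U).
\end{equation}
Set
\begin{equation}\label{E:f}
f\defeq e^sU_t=ie^{-s}g,\qquad P\defeq\Im(\bar UU'),\qquad \mathcal Vh\defeq4|U|^2h+2U^2\bar h .
\end{equation}
The operator $\mathcal V$ is symmetric for $\la\cdot,\cdot\ra$, and
\begin{equation}\label{E:gt}
g_t=-(1+D^2)U_t+\mathcal VU_t,\qquad P'=\Im(\bar Ug).
\end{equation}

We call a solution \emph{regular} if its data are radial and Schwartz. By (F2), the functions $U$, $f$, $g$ and their $s$-derivatives are then $O(e^s)$, $O(e^{2s})$, $O(e^{3s})$, respectively, as $s\to-\infty$. They decay faster than any exponential as $s\to+\infty$. This justifies the computations below.

Define
$$
\Phi(U)\defeq-\la D(1+D^2)U,U\ra+3\int|U|^2P\,ds .
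$$
Since $\Phi=\la DU,g\ra+\int|U|^2P$, the integral on the left of \eqref{E:intro-id} equals $2\pi^2\Phi$, and the next lemma is \eqref{E:intro-id}.

\begin{lemma}\label{L:identity}
For a regular solution,
\begin{equation}\label{E:identity}
\frac{d}{dt}\Phi(U)=-2\|f\|_{L^2}^2-8\int e^{-2s}P^2\,ds .
\end{equation}
\end{lemma}

\begin{proof}
After one integration by parts, the derivative of $\int|U|^2P$ in a direction $h$ is
$$
\int\Big[2\Re(\bar Uh)P-(|U|^2)'\Im(\bar Uh)+2|U|^2\Im(\bar hU')\Big]ds .
$$
The first two terms add up to $2\Im\big(\overline{\bar Uh}\,\bar UU'\big)=2|U|^2\Im(\bar hU')$. So this derivative is $4\la|U|^2DU,h\ra$, and the gradient of $\Phi$ is $-2i(U'''-U'+6|U|^2U')$. Now
$$
U'''-U'+6|U|^2U'=g'+2|U|^2U'-2U^2\bar U'=g'+4iPU,
$$
so the gradient equals $-2ig'+8PU$. Using \eqref{E:U} and $P'=\Im(\bar Ug)$, we find
$$
\frac{d}{dt}\Phi=\la-2ig'+8PU,\,ie^{-2s}g\ra=-\int e^{-2s}\big(|g|^2+4P^2\big)'\,ds .
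$$
A last integration by parts gives \eqref{E:identity}.
\end{proof}

We now modify $\Phi$ at frequencies above a large parameter $K$. Let
$$
\eta(\zeta)=c_K\int_0^\zeta\Big(1+\frac{z^2}{K^2}\Big)^{-2/3}dz,\qquad m(\zeta)=\frac{\zeta-\eta(\zeta)}{1+\zeta^2},
$$
where $c_K\in[\frac12,1]$ is chosen so that $\eta(i)=i$. Both functions are odd, real on $\R$, and holomorphic on $\mathbb C\setminus\{iy:|y|\geq K\}$. Put
$$
w(\xi)=\Big(1+\frac{\xi^2}{K^2}\Big)^{-1/3},\qquad\|f\|_K\defeq\|w\hat f\|_{L^2}.
$$
For $K\geq1$ we have $(1+\xi^2)^{-1/2}\leq w$ and $w^{-1}\leq1+|\xi|/K$. Hence
\begin{equation}\label{E:norms}
\|f\|_{H^{-1}}\leq\|f\|_K,\qquad|\la f,G\ra|\leq\|f\|_K\big(\|G\|_{L^2}+K^{-1}\|G'\|_{L^2}\big).
\end{equation}

\begin{lemma}\label{L:symbols}
If $K$ exceeds an absolute constant, then for all $\xi,\xi'\in\R$,
\begin{gather}
|\eta(\xi)|\lesssim\min(|\xi|,K),\qquad|m(\xi)|\lesssim K^{-1},\qquad\Im\eta(\xi+i)\geq\tfrac14w(\xi)^2,\label{E:symb1}\\
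|m(\xi-i)-m(\xi'+i)|\lesssim\frac{1+|\xi-\xi'|}{(K+|\xi|)(K+|\xi'|)}.\label{E:symb2}
\end{gather}
\end{lemma}

\begin{proof}
For $|y|\leq1$ we have $\eta'(\xi+iy)=c_Kw(\xi)^2(1+O(K^{-1}))$. Since $\Im\eta(\xi+i)=\int_0^1\Re\eta'(\xi+iy)\,dy$, the last bound in \eqref{E:symb1} follows.

The region $\Omega=\{|\Im\zeta|\leq\frac12(K+|\Re\zeta|)\}$ is star-shaped about $0$, and on it $|1+\zeta^2/K^2|\sim1+|\zeta|^2/K^2$. Therefore $|\eta|\lesssim\min(|\zeta|,K)$ on $\Omega$. This gives $|m|\lesssim|\zeta|^{-1}$ at the points of $\Omega$ with $|\zeta|\geq K/4$. By the maximum principle, $|m|\lesssim K^{-1}$ for $|\zeta|\leq K/4$. If $|\Im\zeta|\leq1$, the disc with center $\zeta$ and radius $\frac18(K+|\Re\zeta|)$ lies in $\Omega$. Cauchy's estimate then yields
$$
|m(\zeta)|\lesssim(K+|\zeta|)^{-1},\qquad|m'(\zeta)|\lesssim(K+|\zeta|)^{-2},\qquad|\Im\zeta|\leq1 .
$$
Let $R=K+\max(|\xi|,|\xi'|)$. If $|\xi-\xi'|\geq R/2$, then \eqref{E:symb2} follows from the bound on $m$. Otherwise $K+|\zeta|\geq R/2$ on the segment joining $\xi-i$ to $\xi'+i$, and it follows from the bound on $m'$.
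\end{proof}

Our Lyapunov functional is
\begin{equation}\label{E:F-def}
F_K(U)\defeq\Phi(U)+\la m(D)g,g\ra .
\end{equation}
Insert $g=-(1+D^2)U+N$ with $N=2|U|^2U$, and note that $\la DU,N\ra=2\int|U|^2P$. The terms with three derivatives cancel, and
\begin{equation}\label{E:F-exp}
F_K(U)=-\la\eta(D)(1+D^2)U,U\ra-\int|U|^2P\,ds+2\la\eta(D)U,N\ra+\la m(D)N,N\ra .
\end{equation}
By \eqref{E:symb1}, this formula defines $F_K$ on all of $H^1(\R)$. It is uniformly continuous on bounded sets, and
\begin{equation}\label{E:F-bd}
|F_K(U)|\lesssim K(1+\|U\|_{H^1})^6 .
\end{equation}

\begin{proposition}\label{P:Lyap}
There are absolute constants $K_0\geq1$ and $C_0$ with the following property. Let $u$ be a regular solution and $K\geq K_0$. At every time at which
\begin{equation}\label{E:K-cond}
K^{3/2}\geq C_0\|U\|_{L^\infty}\|U\|_{H^1},
\end{equation}
we have
\begin{equation}\label{E:Lyap}
\frac{d}{dt}F_K(U)\leq-\frac14\|f\|_K^2 .
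\end{equation}
\end{proposition}

\begin{proof}
By \eqref{E:gt},
$$
\frac{d}{dt}\la m(D)g,g\ra=-2\la(D-\eta(D))g,U_t\ra+2\la m(D)g,\mathcal VU_t\ra .
$$
We substitute $g=-ie^sf$ and $U_t=e^{-s}f$. If a symbol $a$ is holomorphic with polynomial growth near the strip $|\Im\zeta|\leq1$, a shift of contour gives $e^{-s}a(D)e^sf=a(D-i)f$. If $a$ is also real on $\R$, it follows that
$$
\la a(D)g,U_t\ra=\la-ia(D-i)f,f\ra=-\int\Im a(\xi+i)\,|\hat f|^2\,d\xi .
$$
We take $a(\zeta)=\zeta-\eta(\zeta)$ and add \eqref{E:identity}. The terms $\pm2\|f\|_{L^2}^2$ cancel, leaving
\begin{equation}\label{E:dF}
\frac{d}{dt}F_K=-2\int\Im\eta(\xi+i)\,|\hat f|^2\,d\xi-8\int e^{-2s}P^2\,ds+8\Im I_1+4\Im I_2,
\end{equation}
where
$$
I_1=\int|U|^2\bar f\;m(D-i)f\,ds,\qquad I_2=\int\bar U^2f\;m(D-i)f\,ds .
$$

Both error terms have a commutator structure. Let
$$
M(\xi,\xi')=(2\pi)^{-1/2}\big(m(\xi-i)-m(\xi'+i)\big).
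$$
Since $|U|^2$ is real and $\overline{m(\xi'-i)}=m(\xi'+i)$,
$$
2i\Im I_1=\iint\widehat{|U|^2}(\xi'-\xi)\,M(\xi,\xi')\,\hat f(\xi)\,\overline{\hat f(\xi')}\,d\xi\,d\xi' .
$$
In $I_2$ we symmetrize in the two factors $f$ and use $m(-\xi'-i)=-m(\xi'+i)$. This gives
$$
2I_2=\iint\widehat{\bar U^2}(\xi'-\xi)\,M(\xi,\xi')\,\hat f(\xi)\,\hat f(-\xi')\,d\xi\,d\xi' .
$$
By \eqref{E:symb2} and Young's inequality with exponents $2,\frac43,\frac43$,
$$
|\Im I_1|+|I_2|\lesssim\big(\||U|^2\|_{H^1}+\|U^2\|_{H^1}\big)\Big\|\frac{\hat f}{K+|\xi|}\Big\|_{L^{4/3}}^2 .
$$
The first factor is $\lesssim\|U\|_{L^\infty}\|U\|_{H^1}$. For the second, observe that $w^{-1}(K+|\xi|)^{-1}\sim K^{-1}(1+|\xi|/K)^{-1/3}$ has $L^4$ norm $\lesssim K^{-3/4}$. H\"older's inequality now gives
$$
|\Im I_1|+|I_2|\lesssim K^{-3/2}\|U\|_{L^\infty}\|U\|_{H^1}\|f\|_K^2 .
$$
By \eqref{E:symb1}, the first term on the right of \eqref{E:dF} is at most $-\frac12\|f\|_K^2$. So \eqref{E:Lyap} holds if $C_0$ is large enough.
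\end{proof}

\section{A priori bounds}\label{S:bounds}

This section is devoted to Theorem \ref{T:bounds}.

\begin{proposition}\label{P:two-point}
Let $u$ be a regular solution and $A\geq1$. If $\|U(t_1)\|_{H^1}\leq A$ and $\|U(t_2)\|_{H^1}\leq A$, then
$$
B\defeq\max_{t_1\leq t\leq t_2}\|U(t)\|_{H^1}\lesssim A^{27}.
$$
\end{proposition}

\begin{proof}
The conserved quantity $e=\|U\|_{H^1}^2-\|U\|_{L^4}^4$ satisfies $|e|\lesssim A^4$. We may therefore assume that $B\geq1$ and $B^2\geq4|e|$. On $[t_1,t_2]$ we then have $\|U\|_{L^4}^4\leq2B^2$. Since $\|U\|_{L^\infty}^3\leq3\|U\|_{L^4}^2\|U'\|_{L^2}$, we also have
\begin{equation}\label{E:amp}
\|U\|_{L^\infty}\lesssim B^{2/3}.
\end{equation}
Thus \eqref{E:K-cond} holds on $[t_1,t_2]$ with $K=CB^{10/9}$, for a large absolute constant $C$. Integrating \eqref{E:Lyap}, and using \eqref{E:F-bd} at the two endpoints, we obtain
\begin{equation}\label{E:budget}
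\int_{t_1}^{t_2}\|f\|_K^2\,dt\lesssim B^{10/9}A^6 .
\end{equation}

To bound this integral from below, we measure the defect $g$ in a norm adapted to $U$. Let
$$
H=4+D^2+|U|^2,\qquad h=H^{-1}g,\qquad\Psi=\la h,g\ra=\la Hh,h\ra .
$$
Then $\Psi(t_1)\leq\|g(t_1)\|_{H^{-1}}^2\lesssim A^6$. At a time $t_*$ where the maximum $B$ is attained,
$$
\la g,U\ra=B^2-2e\geq\tfrac12B^2,\qquad\la HU,U\ra\leq6B^2 .
$$
The Cauchy-Schwarz inequality for the form $\la H\cdot,\cdot\ra$ gives
\begin{equation}\label{E:peak}
\Psi(t_*)\geq\frac{\la g,U\ra^2}{\la HU,U\ra}\geq\frac{B^2}{24}.
\end{equation}
We claim that on $[t_1,t_2]$,
\begin{equation}\label{E:dPsi}
|\partial_t\Psi|\lesssim B^{2/3}\|f\|_K^2 .
\end{equation}
Together with \eqref{E:budget} and \eqref{E:peak}, this gives $B^2\lesssim A^6B^{16/9}$, which is the assertion.

To prove \eqref{E:dPsi}, we begin with bounds on $h$. Since $g=-HU+3(1+|U|^2)U$,
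$$
h=-U+3H^{-1}\big((1+|U|^2)U\big).
$$
The kernel of $H^{-1}$ is positive, and $H^{-1}(4+|U|^2)=1$. Hence $\|h\|_{L^\infty}\leq4\|U\|_{L^\infty}$. Also $H\geq1+|U|^2$ as an operator, so $H^{-1}\leq(1+|U|^2)^{-1}$ and $\la Hh,h\ra\lesssim\|U\|_{H^1}^2+\|U\|_{L^4}^4$. Thus
\begin{equation}\label{E:h-bd}
\|h\|_{L^\infty}\lesssim B^{2/3},\qquad\|h'\|_{L^2}\lesssim B .
\end{equation}

Next let $k=e^{-s}h$. We have $|h|\leq(4+D^2)^{-1}|g|=O(e^{-2|s|})$. By the equation $Hh=g$, the same decay holds for $h''$, and hence for $h'$. So $k\in H^2$, and it solves
$$
-k''-2k'+(3+|U|^2)k=-if .
$$
Pairing with $k$ and using $\la k',k\ra=0$, we get
\begin{equation}\label{E:k-bd}
\|k\|_{H^1}+\|Uk\|_{L^2}\lesssim\|f\|_{H^{-1}}\leq\|f\|_K .
\end{equation}

Now $\partial_t\Psi=2\la g_t,h\ra-2\la U_t,|h|^2U\ra$. By \eqref{E:gt}, $g_t=-HU_t+(3+|U|^2)U_t+\mathcal VU_t$. The leading term drops out, because $\la HU_t,h\ra=\la U_t,g\ra=0$ by \eqref{E:U}. Therefore
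$$
\partial_t\Psi=2\la f,G\ra,\qquad G=(3+5|U|^2)k+2U^2\bar k-U\bar hk .
$$
From \eqref{E:amp}, \eqref{E:h-bd} and \eqref{E:k-bd},
\begin{align*}
\|G\|_{L^2}&\lesssim\|k\|_{L^2}+B^{2/3}\|Uk\|_{L^2}\lesssim B^{2/3}\|f\|_K,\\
\|G'\|_{L^2}&\lesssim B^{4/3}\|k'\|_{L^2}+B^{2/3}\big(\|U'\|_{L^2}+\|h'\|_{L^2}\big)\|k\|_{L^\infty}\lesssim B^{5/3}\|f\|_K .
\end{align*}
Since $K^{-1}B^{5/3}\lesssim B^{5/9}\leq B^{2/3}$, the claim \eqref{E:dPsi} follows from \eqref{E:norms}.
\end{proof}

The second ingredient is a localized virial argument in the manner of Ogawa-Tsutsumi \cite{OT}. The mass may be infinite here, so we control the exterior region by a bootstrap.

\begin{proposition}\label{P:liminf}
If $u$ is a radial solution with $T=\infty$, then
$$
\liminf_{t\to\infty}\|\nabla u(t)\|_{L^2}^2\lesssim1+|E(u)| .
$$
\end{proposition}

\begin{proof}
Write $E=E(u)$ and $r=|x|$. For radial $\beta\in C_c^\infty(\R^4)$,
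\begin{equation}\label{E:virial}
\begin{aligned}
\frac{d}{dt}\int\beta|u|^2&=2\Im\int\partial_r\beta\;\bar u\,\partial_ru,\\
\frac{d^2}{dt^2}\int\beta|u|^2&=\int\big(4\partial_r^2\beta\,|\partial_ru|^2-2\Delta\beta\,|u|^4-\Delta^2\beta\,|u|^2\big).
\end{aligned}
\end{equation}
These standard identities extend from regular solutions to all radial ones by (F1). For $R>0$ define the continuous functions
$$
\mu(t)=\sup_{\rho\geq R}\rho^{-2}\int_{\rho\leq r\leq2\rho}|u(t)|^2dx,\qquad Y(t)=\int_0^t(t-t')\|\nabla u(t')\|_{L^2}^2\,dt' .
$$
Below, $o(\cdot)$ refers to the limit $R\to\infty$. By Hardy's inequality and dominated convergence, $\int_{r\leq\rho}|u_0|^2=o(\rho^2)$ uniformly for $\rho\geq R$. In particular $\mu(0)=o(1)$.

On an interval $I\subset[\log R,\infty)$ of length $\log2$, we have $\int_I|U|^4\leq\|U\|_{L^2(I)}^2\|U\|_{L^\infty(I)}^2\lesssim\mu\|U\|_{H^1(I)}^2$. Summing over such intervals gives
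$$
\int_{r\geq R}|u|^4\,dx\lesssim\mu\,\|\nabla u\|_{L^2}^2 .
$$
Fix a radial $\alpha\in C_c^\infty(\R^4)$ with $\alpha\geq0$, $\partial_r^2\alpha\leq2$, and $\alpha=r^2$ for $r\leq1$. Taking $\beta=R^2\alpha(x/R)$ in \eqref{E:virial}, we obtain
$$
\frac{d^2}{dt^2}\int\beta|u|^2\leq16E-8\|\nabla u\|_{L^2}^2+C\mu\big(1+\|\nabla u\|_{L^2}^2\big).
$$
Let $\delta=1/C$. At $t=0$, the quantity $\int\beta|u|^2$ is $o(R^4)$ and its derivative is $o(R^2)$. If $t\leq R^2$ and $\mu\leq\delta$ on $[0,t]$, two integrations therefore give
\begin{equation}\label{E:Y}
7Y(t)\leq o(R^4)+(1+8|E|)\,t^2 .
\end{equation}

Next take $\beta=\chi(r/\rho)$ with $\rho\geq R$, where $\chi\in C_c^\infty(0,\infty)$ is nonnegative and equals $1$ on $[1,2]$. By Hardy's inequality and conservation of energy, the second derivative in \eqref{E:virial} is $\lesssim\rho^{-2}(\|\nabla u\|_{L^2}^2+|E|)$. At $t=0$, the quantity $\int\beta|u|^2$ is $o(\rho^2)$ and its derivative is $o(1)$. So for $t\leq R^2$,
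\begin{equation}\label{E:mu}
\mu(t)\lesssim o(1)+R^{-4}\big(Y(t)+|E|t^2\big).
\end{equation}
If $t\leq\epsilon R^2$ with $\epsilon\leq1$, and $\mu\leq\delta$ on $[0,t]$, then \eqref{E:Y} and \eqref{E:mu} give $\mu(t)\lesssim o(1)+(1+|E|)\epsilon^2$. Fix $\epsilon=\epsilon(E)$ so small that this implies $\mu(t)\leq\delta/2$ for all large $R$. By continuity, \eqref{E:Y} holds at $t=\epsilon R^2$. Letting $R\to\infty$, we get $\limsup_{t\to\infty}t^{-2}Y(t)\lesssim1+|E|$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:bounds}]
Prop. \ref{P:two-point} gives \eqref{E:two-point} for regular solutions, and (F1) extends it to all radial solutions. Suppose $T=\infty$. By Prop. \ref{P:liminf}, there are arbitrarily large $t_2$ with
$$
\|\nabla u(t_2)\|_{L^2}\lesssim1+|E(u)|^{1/2}\lesssim(1+\|\nabla u_0\|_{L^2})^2 .
$$
Applying \eqref{E:two-point} with $t_1=0$ gives \eqref{E:global-bd}.
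\end{proof}

\section{Comparison to the linear flow}\label{S:linear}

We need two linear estimates. The first is a radial endpoint Strichartz estimate (see Guo-Li-Nakanishi-Yan \cite{GLNY}), and the second is of Kato smoothing type. We include a short proof of both.

\begin{lemma}\label{L:linear}
Let $\phi_0$ be a radial Schwartz function on $\R^4$, and regard $\phi=e^{it\Delta}\phi_0$ as a function of $(t,s)$, with $|x|=e^s$. Then
$$
\|\phi\|_{L^2_tL^\infty_s}+\|\partial_s\phi\|_{L^2_tL^2_s}\lesssim\|\nabla\phi_0\|_{L^2(\R^4)} .
$$
\end{lemma}

\begin{proof}
Let $b(y)=2J_1(\sqrt y)/\sqrt y$, where $J_1$ is the Bessel function. The radial Fourier inversion formula reads
$$
\phi(t,s)=\int_0^\infty e^{-it\omega}\,b(e^{2s}\omega)\,a(\omega)\,d\omega,\qquad a(\omega)=c\,\omega\,\hat\phi_0(\sqrt\omega),
$$
and $\|a\|_{L^2(0,\infty)}=c'\|\nabla\phi_0\|_{L^2}$. If $b$ is replaced by another symbol $\tilde b$, Plancherel's theorem in $t$ shows that the squared $L^2_{t,s}$ norm of the integral is
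$$
\pi\|a\|_{L^2}^2\int_0^\infty|\tilde b(y)|^2\,\frac{dy}{y}.
$$
Put $b_1(y)=b(y)-e^{-y}$. The symbols $yb'$, $b_1$ and $yb_1'$ are all $O(\min(y,y^{-1/4}))$. The first of them gives the bound on $\partial_s\phi$. The other two show that the part $\phi_1$ of $\phi$ with symbol $b_1$ lies in $L^2_tH^1_s\subset L^2_tL^\infty_s$, with the required bound. Finally, $\phi-\phi_1$ is the Poisson integral, at height $e^{2s}$, of the function $t\mapsto\int_0^\infty e^{-it\omega}a(\omega)\,d\omega$. Its supremum in $s$ is controlled in $L^2_t$ by the Hardy-Littlewood maximal theorem.
\end{proof}

For a radial solution we write $u_t=i(\Delta u+2|u|^2u)$. This is a continuous function of $t$ with values in $\dot H^{-1}$.

\begin{proposition}\label{P:ut}
Let $u$ be a radial solution with $\sup_{[0,T)}\|U(t)\|_{H^1}<B$. Fix $K\geq K_0$ with $K^{3/2}\geq C_0B^2$, and put $F(t)=F_K(U(t))$. Then $F$ is bounded and nonincreasing. For $0\leq t_1<t_2<T$ and $\chi\in C_c^\infty(\R)$,
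\begin{align}
\big\|e^{-it_2\Delta}u_t(t_2)-e^{-it_1\Delta}u_t(t_1)\big\|_{\dot H^{-1}}&\lesssim B^2\big(F(t_1)-F(t_2)\big)^{1/2},\label{E:ut}\\
|\la U(t_2)-U(t_1),\chi\ra|&\lesssim\|e^{-s}\chi\|_{H^1}(t_2-t_1)^{1/2}\big(F(t_1)-F(t_2)\big)^{1/2}.\label{E:weak}
\end{align}
In particular, $e^{-it\Delta}u_t(t)$ converges in $\dot H^{-1}$ as $t\nearrow T$.
\end{proposition}

\begin{proof}
Boundedness of $F$ is \eqref{E:F-bd}. All terms in \eqref{E:ut} and \eqref{E:weak} depend continuously on $u(t_1),u(t_2)\in\dot H^1$. By (F1), we may thus assume that $u$ is regular and that $\|U\|_{H^1}<B$ on $[t_1,t_2]$. Since $\|U\|_{L^\infty}\leq\|U\|_{H^1}$, Prop. \ref{P:Lyap} and \eqref{E:norms} give
\begin{equation}\label{E:diss}
\int_{t_1}^{t_2}\|f\|_{H^{-1}}^2\,dt\leq4\big(F(t_1)-F(t_2)\big).
\end{equation}
This proves the monotonicity. It also proves \eqref{E:weak}, because $\la U_t,\chi\ra=\la f,e^{-s}\chi\ra$.

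The function $v=u_t=e^{-2s}f$ solves $v_t=i\Delta v+i(4|u|^2v+2u^2\bar v)$. With $\phi$ as in Lemma \ref{L:linear}, and $dx=2\pi^2e^{4s}ds$, we find
$$
\frac{d}{dt}\Re\int_{\R^4}v\bar\phi\,dx=2\pi^2\la i\mathcal Vf,\phi\ra=2\pi^2\la f,\mathcal V(-i\phi)\ra .
$$
Moreover, $\|\mathcal V(-i\phi)\|_{H^1}\lesssim B^2\big(\|\phi\|_{L^\infty_s}+\|\partial_s\phi\|_{L^2_s}\big)$. We integrate in time and apply Lemma \ref{L:linear} and \eqref{E:diss}. The result is
$$
\Big|\Re\int_{\R^4}\big(e^{-it_2\Delta}v(t_2)-e^{-it_1\Delta}v(t_1)\big)\bar\phi_0\,dx\Big|\lesssim B^2\big(F(t_1)-F(t_2)\big)^{1/2}\|\nabla\phi_0\|_{L^2}.
$$
Since $v$ is radial, this is \eqref{E:ut}. The last assertion follows because $F(t)$ has a limit as $t\nearrow T$.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

The remaining tool is the one-dimensional form of Struwe's compactness theorem \cite{Str}. We first record an elementary fact. If $V\in H^1(\R)$ and $Z_n\rightharpoonup0$ in $H^1(\R)$, then $Z_n\to0$ locally uniformly, so $\|VZ_n\|_{L^2}\to0$. Hence
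\begin{equation}\label{E:split}
g(V+Z_n)-g(V)-g(Z_n)\to0\quad\text{in }L^2(\R).
\end{equation}
Local uniform convergence also shows that $g:H^1\to H^{-1}$ is weakly sequentially continuous.

\begin{lemma}\label{L:PS}
The nonzero solutions of $g(V)=0$ in $H^1(\R)$ are $e^{i\theta}\sech(\cdot-s_0)$. If $V_n$ is bounded in $H^1(\R)$ and $g(V_n)\to0$ in $H^{-1}$, then along a subsequence
\begin{equation}\label{E:PS}
V_n=\sum_{j=1}^Je^{i\theta_j}\sech(\cdot-s_{j,n})+o_{H^1}(1),\qquad s_{j+1,n}-s_{j,n}\to\infty,
\end{equation}
for some $J\geq0$.
\end{lemma}

\begin{proof}
If $g(V)=0$, then $\Im(\bar VV')$ and $|V'|^2-|V|^2+|V|^4$ are constant, hence zero. By ODE uniqueness, a nonzero solution never vanishes. So it has constant phase, and the second identity gives $|V|=\sech(\cdot-s_0)$.

Pairing $g(V_n)$ with $V_n$ gives $\|V_n\|_{H^1}^2\leq2\|V_n\|_{L^\infty}^2\|V_n\|_{L^2}^2+o(1)$. If $\|V_n\|_{L^\infty}\to0$, then \eqref{E:PS} holds with $J=0$. Otherwise, along a subsequence, some translates $V_n(\cdot+s_n)$ converge weakly to a nonzero $V$ with $g(V)=0$. By \eqref{E:split}, the remainder $V_n-V(\cdot-s_n)$ again satisfies the hypotheses. Its squared norm is smaller by $\|\sech\|_{H^1}^2+o(1)$. Its translates by $s_n$ tend weakly to zero, so the centers found at later steps move away from $s_n$. The procedure stops after finitely many steps, and we relabel the centers in increasing order.
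\end{proof}

Suppose that $u$ is not of type I. If $T=\infty$, then $u$ is bounded in $\dot H^1$ by \eqref{E:global-bd}. If $T<\infty$, then $\|\nabla u\|_{L^2}$ is bounded along a sequence $t_n\nearrow T$, and $u$ is bounded by \eqref{E:two-point}. In both cases Prop. \ref{P:ut} applies. Let $F(T)=\lim_{t\nearrow T}F(t)$. Fix $\chi\in C_c^\infty(\R)$ with $\chi\geq0$ and $c_*=\int\chi\sech\,ds>0$.

\medskip

\emph{The case $T<\infty$.} By \eqref{E:weak} and boundedness, $U(t)$ converges weakly in $H^1$ to some $U^*$, which corresponds to a radial $u^*\in\dot H^1$. By Prop. \ref{P:ut}, $u_t(t)$ converges strongly in $\dot H^{-1}$. Equivalently, $g(U(t))$ converges strongly in $H^{-1}$. By weak continuity, its limit is $g(U^*)$. Now \eqref{E:split} gives
$$
g(U(t)-U^*)\to0\quad\text{in }H^{-1},\qquad t\nearrow T .
$$
Let $t_n\nearrow T$ be arbitrary. Along a subsequence, $V_n=U(t_n)-U^*$ has the form \eqref{E:PS}. For a given $j$, put $\chi_n=e^{i\theta_j}\chi(\cdot-s_{j,n})$. Then $\la V_n,\chi_n\ra\to c_*$. On the other hand, letting $t_2\nearrow T$ in \eqref{E:weak},
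$$
|\la V_n,\chi_n\ra|\leq C_\chi\,e^{-s_{j,n}}(T-t_n)^{1/2}\big(F(t_n)-F(T)\big)^{1/2}.
$$
Therefore $e^{s_{j,n}}\ll\sqrt{T-t_n}$. In particular all centers tend to $-\infty$, so the energy decouples:
$$
E(u)=E(u^*)+JE(W).
$$
Since $E(W)=8\pi^2/3\neq0$, the integer $J$ does not depend on the sequence $t_n$. Set $\lambda_{J+1}=\sqrt{T-t}$ and
$$
d(t)=\inf_{\substack{\theta_1,\dots,\theta_J\\ \lambda_1,\dots,\lambda_J}}\Big(\Big\|u(t)-u^*-\sum_{j=1}^Je^{i\theta_j}W_{\lambda_j}\Big\|_{\dot H^1}+\sum_{j=1}^J\frac{\lambda_j}{\lambda_{j+1}}\Big).
$$
Every sequence $t_n\nearrow T$ has a subsequence along which $d\to0$. Hence $d(t)\to0$, and nearly optimal parameters satisfy \eqref{E:res-b}. Finally, $J\geq1$ by (F3).

\medskip

\emph{The case $T=\infty$.} Define the radial function $u_+\in\dot H^1$ by
$$
i\Delta u_+=\lim_{t\to\infty}e^{-it\Delta}u_t(t)\quad\text{in }\dot H^{-1},
$$
and let $u_L=e^{it\Delta}u_+$ and $z=u-u_L$. Then
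$$
\Delta z+2|u|^2u=-i(u_t-i\Delta u_L)\to0\quad\text{in }\dot H^{-1}.
$$
By the dispersive estimate and density, $\|u_L(t)\|_{L^4}\to0$. Hence $|u|^2u-|z|^2z\to0$ in $L^{4/3}\subset\dot H^{-1}$. If $U_L$ denotes the function associated with $u_L$, we conclude that
$$
g(U(t)-U_L(t))\to0\quad\text{in }H^{-1},\qquad t\to\infty .
$$
Let $t_n\to\infty$ be arbitrary. Along a subsequence, $V_n=U(t_n)-U_L(t_n)$ has the form \eqref{E:PS}. Since $-\Delta W_\lambda=2W_\lambda^3$, the $\dot H^1$ inner product of $u_L(t_n)$ with each bubble is $O(\|u_L(t_n)\|_{L^4})$. Therefore
$$
E(u)=\|\nabla u_+\|_{L^2}^2+JE(W),
$$
and again $J$ does not depend on the sequence.

It remains to bound the scales. With $\chi_n$ as before, $\la U_L(t_n),\chi_n\ra\to0$, so $\la U(t_n),\chi_n\ra\to c_*$. Suppose that $e^{s_{j,n}}\geq\epsilon\sqrt{t_n}$ along a subsequence, for some $\epsilon>0$. Then $s_{j,n}\to\infty$, so $\la U(t_0),\chi_n\ra\to0$ for each fixed $t_0$. Applying \eqref{E:weak} on $[t_0,t_n]$ gives
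$$
c_*\leq C_\chi\,\epsilon^{-1}\big(F(t_0)-F(\infty)\big)^{1/2},
$$
which is false for large $t_0$. Hence $e^{s_{j,n}}\ll\sqrt{t_n}$. We obtain \eqref{E:res-c} as in the previous case, with $u_L(t)$ in place of $u^*$ and $\lambda_{J+1}=\sqrt t$.

The three alternatives are mutually exclusive, since \eqref{E:res-b} implies that $u$ is bounded in $\dot H^1$. This completes the proof of Theorem \ref{T:main}. \qed

\medskip

We close with the statement announced in Remark 1. Theorem \ref{T:main} also applies backward in time, through the symmetry $u(t)\mapsto\bar u(-t)$.

\begin{proposition}\label{P:inelastic}
Let $u$ be a radial solution with maximal interval $(T_-,T_+)$. Suppose that at each endpoint, either \emph{(b)} holds with $u^*=0$ or \emph{(c)} holds with $u_+=0$. Then $u\equiv0$, or $u\equiv e^{i\theta}W_\lambda$ for some constants $\theta$ and $\lambda$.
\end{proposition}

\begin{proof}
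The solution is bounded on $(T_-,T_+)$, so Prop. \ref{P:ut} applies on the whole interval with a single $K$. By \eqref{E:F-def}, $F_K(e^{i\theta}\sech)=\Phi(\sech)=0$.

Consider a sum of solitons whose centers separate. For such a sum, $N=2|U|^2U$ equals the sum of the individual nonlinearities up to $o_{L^2}(1)$. The cross terms in \eqref{E:F-exp} then tend to zero, because Fourier multipliers commute with translations and distant translates tend weakly to zero. So $F_K$ tends to zero on such sums.

By uniform continuity of $F_K$ on bounded sets, $F(t)\to0$ at both endpoints. Being monotone, $F$ vanishes identically. By \eqref{E:weak}, $U$ does not depend on time. Thus $g(U)=0$, and Lemma \ref{L:PS} finishes the proof.
\end{proof}

\end{document}
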